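# Regular holonomicity of relative characters beyond spherical subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relative characters of a real reductive group with respect to any two real spherical subgroups are holonomic, and regular holonomic when the twisting characters are trivial on the unipotent radicals. We show that this property characterizes real spherical subgroups. We also prove the conjecture of Aizenbud and Gourevitch that relative characters for Ξ-spherical subgroups are regular holonomic.

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb R$. We identify varieties with their complex points and write $G_{\mathbb R}$ for real points. Lie algebras are complex. The subgroups $H,H_1,H_2$ are algebraic and defined over $\mathbb R$. Fix a minimal real parabolic subgroup $P$, a complex Borel subgroup $B\subset P$, and the fixed group $K$ of a Cartan involution.

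A *representation* is a smooth admissible Fréchet representation of $G_{\mathbb R}$ of moderate growth and finite length. We write $\pi^*$ for the continuous dual and $\hat\pi$ for the smooth contragredient. The *relative character* of $\phi_1\in\pi^*$ and $\phi_2\in\hat\pi^*$ is the distribution
$$\xi_{\phi_1,\phi_2}(f)=\langle\phi_1,\pi(f)\phi_2\rangle .$$
It is *(regular) holonomic* if it generates a (regular) holonomic module over the ring $D(G)$ of algebraic differential operators. Regularity includes regularity at infinity.

A vector $\phi$ is *$\mathfrak h$-finite* if $\dim U(\mathfrak h)\phi<\infty$. It is *tame* for $H$ if, in addition, the Lie algebra of the unipotent radical of $H$ acts nilpotently on $U(\mathfrak h)\phi$. A module is tame if all its vectors are. Thus a character of $\mathfrak h$ is tame when it vanishes on that Lie algebra.

### Previous results

1. Aizenbud, Gourevitch and Minchenko [AGM] proved that $\xi_{\phi_1,\phi_2}$ is holonomic if the $\phi_i$ are $\mathfrak h_i$-eigenfunctionals and the $H_i$ are *spherical*, that is, have an open orbit on $G/B$.

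2. Li [Li] proved regularity in the same setting for tame characters.

3. Let $\Xi$ be a closed $G$-stable subset of the nilpotent cone $\mathcal N\subset\mathfrak g^*$. Call $H$ *$\Xi$-spherical* if $\dim(O\cap\mathfrak h^\perp)\le\frac12\dim O$ for every orbit $O\subset\Xi$. Write $\mathcal V(I)\subset\mathfrak g^*$ for the zero set of $\operatorname{gr}I$, for an ideal $I\subset U(\mathfrak g)$, and put $\Xi(\pi)=\mathcal V(\operatorname{Ann}\pi)$. Aizenbud and Gourevitch [AG] proved holonomicity when the $H_i$ are $\Xi$-spherical and $\Xi(\pi)\subset\Xi$. They conjectured regularity [AG, §1].

These results use conditions on complex geometry that make the equations satisfied by $\xi_{\phi_1,\phi_2}$ a holonomic system. They do not cover all *real spherical* subgroups, those for which $H_{\mathbb R}$ has an open orbit on $G_{\mathbb R}/P_{\mathbb R}$. This is the class characterized by finiteness of multiplicities [KO].

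### New results

**Theorem A.** *Let $H_1,H_2$ be real spherical and let $\pi$ be any representation. If each $\phi_i$ is $\mathfrak h_i$-finite, then $\xi_{\phi_1,\phi_2}$ is holonomic. If each $\phi_i$ is tame, it is regular holonomic.*

*Conversely, if $H$ is not real spherical, there are a principal series $\pi$ and functionals $\phi_1\in(\pi^*)^{H_{\mathbb R}}$, $\phi_2\in(\hat\pi^*)^{K_{\mathbb R}}$ whose relative character is not holonomic.*

Since $K$ is spherical, the real spherical subgroups form the largest class of subgroups to which the theorem of [AGM] extends.

For example, the unipotent radical $N_P$ of $P$ is always real spherical, so Bessel distributions are holonomic on every real reductive group. For $G_{\mathbb R}=SO(n+1,1)$ with $n\ge3$, the group $N_P$ has infinitely many orbits on the complex quadric $G/P$. Indeed, it acts trivially on $\ell^\perp/\ell$, where $\ell$ is the isotropic line fixed by $P$. By the orbit criterion in [AG, §1], result 3 then does not apply to the principal series.

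**Theorem B (the Aizenbud–Gourevitch conjecture).** *Let $H_1,H_2$ be $\Xi$-spherical and let $\Xi(\pi)\subset\Xi$. If each $\phi_i$ is tame, for instance $\mathfrak h_i$-invariant, then $\xi_{\phi_1,\phi_2}$ is regular holonomic.*

The positive assertions are cases of one theorem. For a real parabolic subgroup $Q\supset P$ and $g\in G$, put
$$V_g=\Xi\cap\mathfrak h^\perp\cap(\operatorname{Ad}(g)\mathfrak q)^\perp,\qquad V=\{(g,\alpha):\alpha\in V_g\}\subset G\times\mathfrak g^*.$$

**Definition.** The triple $(H,Q,\Xi)$ is *thin* if for all $k\ge0$
$$\operatorname{codim}_{G_{\mathbb R}}\{g\in G_{\mathbb R}:\dim_{\mathbb C}V_g\ge k\}\ \ge\ k .$$
We say that $H$ *controls* $\pi$ if $\pi$ has a finite filtration by closed subrepresentations such that, for each successive quotient $\rho$, there is a thin triple $(H,Q,\Xi)$ with the following two properties:

- $\Xi(\rho)\subset\Xi$;
- $\rho$ is a quotient of $\operatorname{Ind}_{Q_{\mathbb R}}^{G_{\mathbb R}}\sigma$ for some irreducible finite-dimensional $\sigma$.

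Thinness involves only the fibres of $V$ over real points. It allows $\dim V>\dim G$.

**Theorem C.** *Suppose that $H_1$ controls $\pi$, that $H_2$ controls $\hat\pi$, and that each $\phi_i$ is $\mathfrak h_i$-finite.*

1. *The distribution $\xi_{\phi_1,\phi_2}$ is holonomic.*
2. *If both $\phi_i$ are tame, it is regular holonomic.*
3. *If the $\phi_i$ are eigenfunctionals and $\xi_{\phi_1,\phi_2}\ne0$, tameness is also necessary for regularity.*

**Proposition 1.1.** *The subgroup $H$ controls $\pi$ in each of these cases:*

- *(a) $H$ is real spherical;*
- *(b) $H$ is $\Xi$-spherical and $\Xi(\pi)\subset\Xi$;*
- *(c) $H_{\mathbb R}$ has finitely many orbits on $G_{\mathbb R}/Q_{\mathbb R}$, and $\pi$ is a quotient of $\operatorname{Ind}_{Q_{\mathbb R}}^{G_{\mathbb R}}\sigma$ with $\dim\sigma<\infty$.*

*Proof.* (c) Take $\Xi=\mathcal N$. Then $\dim V_g$ is the codimension of the $H_{\mathbb R}$-orbit of $gQ_{\mathbb R}$. Finiteness of the number of orbits therefore gives thinness. Filter $\pi$ using a composition series of $\sigma$.

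In the other cases use a composition series of $\pi$ and take $Q=P$. By Casselman's theorem, every irreducible representation is a quotient of a principal series [Wa].

(a) A real spherical subgroup has finitely many orbits on $G_{\mathbb R}/P_{\mathbb R}$ [KrS], so $(H,P,\mathcal N)$ is thin.

(b) For a nilpotent orbit $O$ we have $\dim(O\cap\mathfrak p^\perp)\le\dim(O\cap\mathfrak b^\perp)=\frac12\dim O$ [CG, §3.3]. Hence the fibre of $V$ over any $\alpha\in O\cap\mathfrak h^\perp$ has dimension at most $\dim G-\frac12\dim O$. Thus $\dim V\le\dim G$, which implies thinness. ∎

Since $\Xi(\hat\pi)=\Xi(\pi)$, Theorem C implies Theorem B and the first half of Theorem A. Case (c) includes Tauchi's examples [Ta], in which multiplicities are infinite. Ochiai [Oc] analysed the $D$-modules in two of those examples by explicit computation. We do not claim that control is necessary for an individual $\pi$.

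There are two main ideas. Holonomicity comes from the fact that every submodule of a module of distributions has a support with Zariski dense real points (§4). Regularity comes from counting: an irregular module has uncountably many rescalings, while our hypotheses allow only countably many modules (§3).

## 2. Standard tools

We use left $D$-modules, identifying distributions with generalized functions by Haar measure.

Holonomic modules have finite length. Both holonomicity and regular holonomicity are preserved by subquotients, extensions, and derived inverse images, direct images and tensor products. A holonomic complex is regular if and only if its inverse image on every smooth curve is regular [HTT, Chs. 3 and 6]. Consequently, regularity can be checked on the strata of a finite stratification, or after inverse image under a smooth surjection.

Let $l,r:U(\mathfrak g)\to D(G)$ be the left and right regular actions. Identify $T^*G$ with $G\times\mathfrak g^*$ so that $l(x)$ has symbol $(g,\alpha)\mapsto\alpha(x)$ for $x\in\mathfrak g$.

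**Lemma 2.1.** *Suppose a $D(G)$-module $L$ is generated by a finite-dimensional subspace $E$ which is stable under $l(\mathfrak h)$ and $r(\mathfrak q)$ and killed by $l(I)$, where $\mathcal V(I)\subset\Xi$. Then $\operatorname{Ch}L\subset V$.*

*Proof.* Use the good filtration generated by $E$. The symbols of $l(\mathfrak h)$, $r(\mathfrak q)$ and $l(I)$ kill the generators of $\operatorname{gr}L$. ∎

### Equivariance

Let a connected linear algebraic group $J$ act on a smooth affine variety $Y$, with action map $a:J\times Y\to Y$. Let $\kappa$ be a character of $\mathfrak j$. A $D(Y)$-module $L$ is *$(J,\kappa)$-equivariant* if the $\mathfrak j$-module $L\otimes\mathbb C_{-\kappa}$ integrates to a rational $J$-module.

The adjoint action of $J$ on $D(Y)$ is rational. So equivariance, and likewise tameness, can be checked on a $\mathfrak j$-stable generating subspace.

Let $\mathcal O_\kappa=D(J)\otimes_{U(\mathfrak j)}\mathbb C_\kappa$, formed using left translations. This rank one connection is regular exactly when $\kappa$ is tame. Indeed, for tame $\kappa$ it is pulled back from a connection $\prod t_i^{s_i}$ on a torus. Otherwise its restriction to some subgroup $\mathbb G_a$ is $e^{st}$ with $s\ne0$.

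**Lemma 2.2.** *$L$ is $(J,\kappa)$-equivariant if and only if $a^*L\cong\mathcal O_\kappa\boxtimes L$.*

*Proof.* A rational action gives the usual isomorphism $1\otimes m\mapsto(j\mapsto j^{-1}m)$.

Conversely, $m\mapsto1\otimes m$ embeds $L$ in $a^*L$ as a $\mathfrak j$-module, where $\mathfrak j$ acts on $J\times Y$ by left translation in the first factor. For this action $\mathcal O_\kappa\boxtimes L$ is a sum of copies of $\mathbb C[J]\otimes\mathbb C_\kappa$. A $\mathfrak j$-submodule of a rational $J$-module is rational. ∎

### Localization

Write $B=TN$, and let $B$ act on $G$ by right translation. For a character $\lambda$ of $\mathfrak b$, the $(B,\lambda)$-equivariant $D(G)$-modules $L$ correspond to quasi-coherent modules $\mathcal L$ over a sheaf of twisted differential operators on $G/B$. The $\mathfrak g$-module of global sections of $\mathcal L$ is
$$L^\lambda=\{m\in L: r(y)m=\lambda(y)m\text{ for all }y\in\mathfrak b\}.$$
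The cohomology of $\mathcal L$ is the rational $B$-cohomology of $L\otimes\mathbb C_{-\lambda}$. It is therefore computed by the complex of $\mathfrak g$-modules
$$C_\lambda(L)=C^\bullet(\mathfrak n,L\otimes\mathbb C_{-\lambda})^T .$$
The left adjoint of $L\mapsto L^\lambda$ is
$$\Delta_\lambda(M)=D(G)\otimes_{U(\mathfrak g\times\mathfrak b)}(M\boxtimes\mathbb C_\lambda).$$

We use the Beilinson–Bernstein theorem in the following form [BB; HTT, Ch. 11].

- **(B1)** All cohomology groups of $C_\lambda(L)$ have an infinitesimal character $\theta_\lambda$ depending only on $\lambda$.
- **(B2)** Every infinitesimal character is $\theta_\mu$ for some $\mu$ with the following properties. Higher cohomology of $C_\mu(L)$ always vanishes, and $M\to\Delta_\mu(M)^\mu$ is an isomorphism whenever $M$ has infinitesimal character $\theta_\mu$. Call such $\mu$ *dominant*.
- **(B3)** Every coset $\lambda+X^*(B)$ contains a $\mu$ for which $L\mapsto L^\mu$ is an equivalence onto the $\mathfrak g$-modules with infinitesimal character $\theta_\mu$.

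We also use two facts about primitive ideals. Only finitely many have a given infinitesimal character [Du]. And a simple $\mathfrak g$-module $M$ with associated variety $\operatorname{AV}(M)$ satisfies [Lo, Theorem 1.1(1)]
$$\mathcal V(\operatorname{Ann}M)=\overline{G\cdot\operatorname{AV}(M)}.\tag{1}$$

## 3. Regularity by rescaling

**Proposition 3.1.** *For each smooth complex variety $Y$ and real $c>0$ there is an exact autoequivalence $S_c$ of the category of holonomic $D_Y$-modules with these properties.*

1. *$\operatorname{Ch}(S_cL)=\operatorname{Ch}L$.*
2. *$S_c$ commutes with $\boxtimes$ and with the cohomology modules of inverse images. Also $S_cL\cong L$ for regular $L$.*
3. *If $L$ is not regular, the modules $S_cL$, $c>0$, are pairwise non-isomorphic.*

*Proof.* This is a formal consequence of the irregular Riemann–Hilbert correspondence of D'Agnolo and Kashiwara [DK1]. Its essential image was described by Mochizuki [Mo] and Ito [It1]. We use Ito's algebraic version [It2, §3].

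Enhanced ind-sheaves on $Y$, bordered by a smooth completion, are represented by complexes of ind-sheaves on $Y\times\mathbb R_t$. The unit for convolution in $t$ is $\mathbb C^E=\text{“}\varinjlim\text{”}_{s\to+\infty}\mathbb C_{\{t\ge s\}}$. Its convolution with $\mathbb C_{\{t+f\ge0\}}$ is denoted $\mathbb E^f$. We need three results.

- **(R1)** The functor $\operatorname{Sol}^E$ is an anti-equivalence from $D^b_{\rm hol}(D_Y)$ onto the algebraic $\mathbb C$-constructible enhanced ind-sheaves. These are defined by requiring each cohomology object to have normal form, after restriction to algebraic strata and pullback by modifications and ramified covers. Normal form means being locally a finite sum of copies of $\mathbb C^E$ off a normal crossings divisor, and a finite sum $\bigoplus\mathbb E^{\operatorname{Re}\varphi}$ on sectors along it, with the $\varphi$ in a good set of irregular values.

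- **(R2)** $\operatorname{Sol}^E$ commutes with inverse images and turns $\boxtimes$ into external convolution. Its sheafification is the ordinary solution functor $\operatorname{Sol}$. For regular $L$, the object $\operatorname{Sol}^E L$ is $\mathbb C^E$ tensored with the pullback of $\operatorname{Sol}L$.

- **(R3)** Let $E$ be a connection on a curve. On a small sector at a puncture, $\operatorname{Sol}^E E\cong\bigoplus\mathbb E^{\operatorname{Re}\varphi}$, where $\varphi$ runs over the exponential factors with multiplicity. This direct sum determines the polar parts of the $\varphi$ [DK2].

Let $m_c$ be direct image under $(y,t)\mapsto(y,ct)$. The map $t\mapsto ct$ is an automorphism of the ordered group $\mathbb R$ and extends to $[-\infty,+\infty]$. Hence $m_c$ commutes with convolution, cohomology objects and all operations in the variable $y$. It fixes $\mathbb C^E$ and does not change sheafification. Moreover
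$$m_c\mathbb E^f\cong\mathbb E^{cf}.$$
Multiplication by $c$ preserves good sets of irregular values, so $m_c$ preserves the category in (R1). Define $S_c$ by $\operatorname{Sol}^E\circ S_c=m_c\circ\operatorname{Sol}^E$. Its inverse is $S_{1/c}$.

By (R2), $\operatorname{Sol}(S_cL)\cong\operatorname{Sol}L$. A holonomic complex is a module exactly when its solution complex, shifted by $\dim Y$, is perverse. So $S_c$ preserves modules. The characteristic variety is the microsupport of the solution complex [KaS, Theorem 11.3.3], which gives property 1. Property 2 follows from (R2).

Suppose $L$ is irregular. On some smooth curve, a cohomology module of the inverse image of $L$ is an irregular connection. At some puncture, its finite set $\Phi$ of exponential factors (taken as polar parts) contains a nonzero element. If $S_cL\cong S_{c'}L$, then property 2 and (R3) give $c\Phi=c'\Phi$. Comparing the largest absolute values of the coefficients gives $c=c'$. ∎

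**Proposition 3.2.** *Let $L$ be a simple holonomic $D(G)$-module with support $Z$, tame for $H\times Q$. Suppose that $\operatorname{Ch}L\subset G\times\Xi$ and that*
$$\dim Z+\dim V_z\le\dim G\quad\text{for general }z\in Z.\tag{2}$$
*Then $L$ is regular.*

*Proof.* Put $L_c=S_cL$. Each $L_c$ is simple and has the same characteristic variety and support as $L$. By Proposition 3.1(3), it suffices to show that the $L_c$ lie in countably many isomorphism classes.

*Step 1: equivariance.* Choose a finite connected cover $J$ of $H^\circ\times Q$ whose Levi subgroup is the product of a torus and a simply connected semisimple group.

By tameness, $L$ contains a finite-dimensional irreducible $\mathfrak j$-module on which the unipotent radical acts trivially. This is a rational $J$-module twisted by a tame character $\kappa$. It generates $L$, so $L$ is $(J,\kappa)$-equivariant.

By Lie's theorem, $L$ also contains an $r(\mathfrak b)$-eigenvector. So it is $(B,\mu)$-equivariant for some $\mu$, which we may choose as in (B3).

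The connections $\mathcal O_\kappa$ and $\mathcal O_\mu$ are regular. By Lemma 2.2 and Proposition 3.1(2), every $L_c$ is both $(J,\kappa)$-equivariant and $(B,\mu)$-equivariant.

*Step 2: annihilators.* By (B3), $M_c=L_c^\mu$ is a simple $\mathfrak g$-module with infinitesimal character $\theta_\mu$. Its annihilator $I_c$ therefore ranges over a finite set.

Choose a good filtration on the corresponding sheaf $\mathcal L_c$ on $G/B$. Then $\operatorname{gr}M_c$ embeds in $\Gamma(\operatorname{gr}\mathcal L_c)$. Since the moment map $T^*(G/B)\to\mathfrak g^*$ is proper, the latter is a finitely generated $S(\mathfrak g)$-module supported on the image of $\operatorname{Ch}\mathcal L_c$. This image is the projection of $\operatorname{Ch}L_c$ to $\mathfrak g^*$. Thus $\operatorname{AV}(M_c)\subset\Xi$, and (1) gives $\mathcal V(I_c)\subset\Xi$.

*Step 3: counting.* The subspace of $L_c$ killed by $l(I_c)$ is nonzero and $\mathfrak j$-stable. Choose an irreducible finite-dimensional $\mathfrak j$-submodule $E_c$ in it. Since $E_c\otimes\mathbb C_{-\kappa}$ is an irreducible rational $J$-module, there are countably many possibilities for $E_c$ up to isomorphism.

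Let $I_Z\subset\mathbb C[G]$ be the ideal of $Z$, and choose $n_c$ with $I_Z^{n_c}E_c=0$. Then $L_c$ is a quotient of
$$N_c=\bigl(D(G)\otimes_{U(\mathfrak j)}E_c\bigr)\Big/D(G)\bigl(l(I_c)+I_Z^{n_c}\bigr)(1\otimes E_c).$$
There are only countably many such modules $N_c$.

Each $N_c$ is supported on $Z$, and $\operatorname{Ch}N_c\subset V$ by Lemma 2.1. By (2), there is an open set $W\subset G$ meeting $Z$ on which every $N_c$ is holonomic, and hence of finite length. Each $L_c|_W$ is a simple quotient of $N_c|_W$. So there are countably many possibilities for $L_c|_W$. Finally, $L_c$ is the minimal extension of $L_c|_W$, and is determined by it. ∎

## 4. Induction on real supports

**Proposition 4.1.** *Let $(H,Q,\Xi)$ be thin. Let $E$ be a finite-dimensional space of distributions of finite order on $G_{\mathbb R}$. Suppose that $E$ is stable under $l(\mathfrak h)$ and $r(\mathfrak q)$ and killed by $l(I)$, where $\mathcal V(I)\subset\Xi$.*

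*Then $D(G)E$ is holonomic. It is regular if $E$ is tame for $H\times Q$.*

*Proof.* We prove each assertion for all submodules $L\subset D(G)E$, by Noetherian induction on the algebraic support $Z$ of $L$. Assume $L\ne0$. By Lemma 2.1, $\operatorname{Ch}L\subset V$.

Choose generators $u_1,\dots,u_s$ of $L$, and let $\Sigma\subset G_{\mathbb R}$ be the union of their supports as distributions. A regular function $f$ vanishes on $Z$ exactly when some power of $f$ kills all the $u_i$. The $u_i$ have finite order, so this happens exactly when $f$ vanishes on $\Sigma$ [Hö, Theorem 2.3.3]. Thus $Z$ is the Zariski closure of $\Sigma$.

Let $Z_0$ be an irreducible component of $Z$. Choose an affine open subset $\iota:W\hookrightarrow G$ such that $\varnothing\ne W\cap Z\subset Z_0$ and such that $\dim V_z$ is a constant $k$ on $W\cap Z$.

The semialgebraic set $W\cap Z\cap G_{\mathbb R}$ is Zariski dense in $Z_0$. Its real dimension is therefore $\dim Z_0$. Thinness gives
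$$\dim Z_0+k\le\dim G.\tag{3}$$
Hence $L|_W$ is holonomic, and so is $\iota_*(L|_W)$. The kernel of
$$L\longrightarrow\iota_*(L|_W)\tag{4}$$
is a submodule supported on $Z\setminus W$, so it is holonomic by induction. Thus $L$ is holonomic.

Now suppose that $E$ is tame. Then all composition factors of $L$ are tame. Those with support $Z_0$ are regular by (3) and Proposition 3.2. Shrink $W$, keeping $W\cap Z_0\ne\varnothing$, so that the other composition factors vanish on it. Then $L|_W$ and $\iota_*(L|_W)$ are regular. The kernel of (4) is regular by induction, so $L$ is regular. ∎

## 5. From the flag variety to the group

This section is a variant of the horocycle transform arguments of Ginzburg [Gi] and Li [Li]. Let $\mathsf P$ denote either the property "holonomic" or the property "regular holonomic". A bounded complex has $\mathsf P$ if its cohomology modules do.

**Lemma 5.1.** *Let a connected linear algebraic group $J$ act on smooth affine varieties $Y$ and $A$. Suppose that it preserves a volume form on $A$ and has finitely many orbits on $Y\times A$. If $\kappa$ is tame and the $D(A)$-module $L$ has $\mathsf P$, then*
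$$D(Y)\otimes^{\mathbf L}_{U(\mathfrak j)}(L\otimes\mathbb C_\kappa)$$
*has $\mathsf P$.*

*Proof.* Represent $\mathcal K=D(Y\times A)\otimes^{\mathbf L}_{U(\mathfrak j)}\mathbb C_\kappa$ by the Chevalley–Eilenberg complex $D(Y\times A)\otimes\bigwedge^\bullet\mathfrak j$. Each cohomology module $\mathcal H$ is coherent. It is also $(J,\kappa)$-equivariant: by Cartan's homotopy formula, left multiplication by $x-\kappa(x)$ agrees on cohomology with the adjoint action of $x\in\mathfrak j$.

Hence $\operatorname{Ch}\mathcal H$ lies in the union of the conormal bundles of the finitely many orbits, and $\mathcal H$ is holonomic. By Lemma 2.2, its derived inverse image under an orbit map $J\to Y\times A$ is $\mathcal O_\kappa$ tensored with a complex of vector spaces. So $\mathcal H$ is regular on each orbit, and therefore regular.

Make $L$ a right module $L^t$ using the invariant volume form. Comparing Chevalley–Eilenberg complexes gives
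$$D(Y)\otimes^{\mathbf L}_{U(\mathfrak j)}(L\otimes\mathbb C_\kappa)\cong L^t\otimes^{\mathbf L}_{D(A)}\mathcal K .$$
The right side is the direct image to $Y$ of $\operatorname{pr}_A^*L\otimes^{\mathbf L}_{\mathcal O}\mathcal K$. It therefore has $\mathsf P$. ∎

**Lemma 5.2.** *Let $L,L_1,L_2$ be $D(G)$-modules with $\mathsf P$ that are $B$-equivariant with characters $\lambda,\lambda_1,\lambda_2$. For any $\mu$, the following complexes have $\mathsf P$:*

- *(i) $\mathbf L\Delta_\mu(C_\lambda(L))$;*
- *(ii) $D(G)\otimes^{\mathbf L}_{U(\mathfrak g\times\mathfrak g)}\bigl(C_{\lambda_1}(L_1)\boxtimes C_{\lambda_2}(L_2)\bigr)$.*

*Proof.* The $T$-invariant summand of $C^\bullet(\mathfrak b,L\otimes\mathbb C_{-\lambda})$ is $\bigwedge^\bullet\mathfrak t^*\otimes C_\lambda(L)$, with zero differential on the first factor. By Poincaré duality for $\mathfrak b$, the complex $C_\lambda(L)$ is thus a direct summand of a shift of $\mathbb C\otimes^{\mathbf L}_{U(\mathfrak b)}(L\otimes\mathbb C_{\lambda'})$ for some character $\lambda'$. Every character of $\mathfrak b$ is tame.

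For (i), apply Lemma 5.1 to $Y=A=G$, $J=G\times B\times B$ and $\kappa=(0,\mu,\lambda')$, with the action
$$(g,b,b')\cdot(y,x)=(gyb^{-1},\,gxb'^{-1}).$$
For (ii), apply it to $Y=G$, $A=G^2$, $J=G^2\times B^2$ and the module $L_1\boxtimes L_2$, with the action
$$(g_1,g_2,b_1,b_2)\cdot(y,x_1,x_2)=(g_1yg_2^{-1},\,g_1x_1b_1^{-1},\,g_2x_2b_2^{-1}).$$
In both cases the orbits are indexed by the finite set $B\backslash G/B$. ∎

Call a $\mathfrak g$-module *$\mathsf P$-good* if it is isomorphic to $L^\mu$, where $\mu$ is dominant and $L$ is a $(B,\mu)$-equivariant module with $\mathsf P$.

**Lemma 5.3.** *Let $L$ be $(B,\lambda)$-equivariant with $\mathsf P$, where $\lambda$ is arbitrary. Then every $\mathfrak g$-submodule of $L^\lambda$ is $\mathsf P$-good.*

*Proof.* Choose a dominant $\mu$ with $\theta_\mu=\theta_\lambda$. Consider any bounded complex $C$ of $\mathfrak g$-modules such that its cohomology has infinitesimal character $\theta_\mu$ and $\mathbf L\Delta_\mu C$ has $\mathsf P$. We claim that all its cohomology modules are $\mathsf P$-good.

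Let $M=H^d(C)$ be the top nonzero cohomology. By right exactness, $\Delta_\mu M=H^d(\mathbf L\Delta_\mu C)$, and this has $\mathsf P$. By (B2), $M$ is quasi-isomorphic to $C_\mu(\Delta_\mu M)$. So $M$ is $\mathsf P$-good, and $\mathbf L\Delta_\mu M$ has $\mathsf P$ by Lemma 5.2(i). The triangle
$$\tau_{<d}C\to C\to M[-d]$$
shows that $\tau_{<d}C$ satisfies the same hypotheses as $C$. The claim follows by induction on the number of nonzero cohomology modules.

By (B1) and Lemma 5.2(i), the claim applies to $C_\lambda(L)$. Hence $L^\lambda\cong L_0^\mu$ for some $L_0$ with $\mathsf P$.

Given a submodule $M'\subset L_0^\mu$, let $L'$ be the image of $\Delta_\mu M'\to L_0$. It has $\mathsf P$. By (B2), the functor $(\cdot)^\mu$ is exact and $(L')^\mu=M'$. ∎

## 6. Proof of Theorem C

Take $\mathsf P$ to be "holonomic" for part 1 and "regular holonomic" for part 2.

**Step 1: one functional.** Suppose that $H$ controls $\pi$ and that $\phi\in\pi^*$ is $\mathfrak h$-finite, and tame in the case of part 2. We show that $U(\mathfrak g)\phi$ has a finite filtration with $\mathsf P$-good quotients.

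The module $U(\mathfrak g)\phi$ is Noetherian and locally $\mathfrak h$-finite, and it is tame if $\phi$ is. The filtration of $\pi$ induces a filtration on it. Each successive quotient embeds in some $\rho^*$, with $\rho$ as in the definition of control. It has the form $M=U(\mathfrak g)E_0$ for a finite-dimensional $\mathfrak h$-submodule $E_0\subset\rho^*$.

Let $Q,\Xi,\sigma$ be the data attached to $\rho$. The space $\rho^*$ embeds in the dual of $\operatorname{Ind}\sigma$. So each $\psi\in\rho^*$ is a vector-valued distribution $F_\psi$ on $G_{\mathbb R}$ satisfying
$$F_\psi(gq)=\sigma'(q)^{-1}F_\psi(g)\qquad(q\in Q_{\mathbb R}),$$
where $\sigma'$ is a twist of $\sigma^*$ by a character. It has finite order because $G_{\mathbb R}/Q_{\mathbb R}$ is compact.

Let $E$ be the span of the distributions $\langle w,F_\psi\rangle$ for $w\in\sigma'^*$ and $\psi\in E_0$. It is finite-dimensional and stable under $l(\mathfrak h)$ and $r(\mathfrak q)$. It is killed by $l(\operatorname{Ann}\rho^*)$, and
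$$\mathcal V(\operatorname{Ann}\rho^*)=-\Xi(\rho)=\Xi(\rho)\subset\Xi .$$
The Lie algebra of the unipotent radical of $Q$ equals $[\mathfrak q,\operatorname{rad}\mathfrak q]$, so it acts nilpotently on every finite-dimensional $\mathfrak q$-module. Thus $E$ is tame if $E_0$ is. By Proposition 4.1, $D(G)E$ has $\mathsf P$.

Choose a nonzero $\mathfrak b$-eigenvector $v\in\sigma'^*$. Its $Q_{\mathbb R}$-translates span $\sigma'^*$, so the $\mathfrak g$-map $\psi\mapsto\langle v,F_\psi\rangle$ is injective. Its values are $r(\mathfrak b)$-eigenvectors with a fixed character $\lambda$.

Let $L\subset D(G)E$ be generated by the image of $E_0$. Then $L$ is $(B,\lambda)$-equivariant, $L$ has $\mathsf P$, and $M$ embeds in $L^\lambda$. By Lemma 5.3, $M$ is $\mathsf P$-good.

**Step 2: two functionals.** Put $M_i=U(\mathfrak g)\phi_i$. The map $\psi_1\otimes\psi_2\mapsto\xi_{\psi_1,\psi_2}$ is equivariant for $(l,r)$. So $D(G)\xi_{\phi_1,\phi_2}$ is a quotient of
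$$D(G)\otimes_{U(\mathfrak g\times\mathfrak g)}(M_1\boxtimes M_2).\tag{5}$$
By Step 1 and right exactness, it suffices to show that (5) has $\mathsf P$ when $M_1$ and $M_2$ are $\mathsf P$-good. In that case (B2) shows that $M_i$ is quasi-isomorphic to a complex $C_{\mu_i}(L_i)$, where $L_i$ has $\mathsf P$. Then (5) is the degree zero cohomology of the complex in Lemma 5.2(ii). This proves parts 1 and 2.

**Step 3: necessity of tameness.** Let $\kappa$ be the pair of eigencharacters. The nonzero module $L=D(G)\xi_{\phi_1,\phi_2}$ is $(J,\kappa)$-equivariant for $J=H_1^\circ\times H_2^\circ$. If $L$ is regular, so is $a^*L\cong\mathcal O_\kappa\boxtimes L$. Restrict to $J\times\{g\}$, where $g$ is a general point of the support of $L$. The derived fibre of $L$ at $g$ is nonzero, so $\mathcal O_\kappa$ is regular. Hence $\kappa$ is tame. ∎

## 7. The converse in Theorem A

Suppose that $H$ is not real spherical, and put $X=G_{\mathbb R}/P_{\mathbb R}$. We produce many invariant functionals from an invariant function on $X$, in the spirit of [KO]. We then show that there are too many for all their relative characters to be holonomic.

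Since $X$ is Zariski dense in $G/P$, the group $H$ has no open orbit on $G/P$. By Rosenlicht's theorem there is a nonconstant $H$-invariant rational function $f$ on $G/P$. The field of invariants is stable under complex conjugation, so we may take $f$ to be real. Its values on $X$ contain an interval.

Let $\pi$ be the principal series of smooth densities on $X$. Let $m\in\pi\subset\hat\pi^*$ be the $K_{\mathbb R}$-invariant probability density. For $F$ in the Banach space $C_b(\mathbb R)$ of bounded continuous complex functions, $F\circ f\in L^\infty(X)$ defines a functional $\phi_F\in(\pi^*)^{H_{\mathbb R}}$. The relative character of $(\phi_F,m)$ is the Poisson integral
$$\xi_F(g)=\int_XF(f(gx))\,dm(x).$$

**The map $F\mapsto\xi_F$ has infinite rank.** Let $x_0\in X$ be the base point. Choose an element $t$ of a maximal split torus of $P_{\mathbb R}$ such that $t^nx\to x_0$ for all $x$ in the open Bruhat cell around $x_0$. This cell has full measure. By dominated convergence,
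$$\xi_F(gt^n)\longrightarrow F(f(gx_0))$$
whenever $f$ is regular at $gx_0$. Thus $\xi_F$ determines $F$ on an interval.

**Some $\xi_F$ has infinitely many algebraically independent derivatives.** The density of $g_*m$ with respect to $m$ is real analytic on $G_{\mathbb R}\times X$, and $X$ is compact. So $\xi_F$ is real analytic, and for $d\in D(G)$ the functional
$$c_d(F)=(d\xi_F)(e)$$
is continuous on $C_b(\mathbb R)$. These functionals determine $\xi_F$, because it is right $K_{\mathbb R}$-invariant and $G_{\mathbb R}/K_{\mathbb R}$ is connected. Hence they span an infinite-dimensional space.

Fix a model over $\mathbb Q$ of the complex group $G$. For a subfield $k\subset\mathbb C$, let $D_k\subset D(G)$ consist of the operators defined over $k$. Choose $d_1,d_2,\ldots\in D_{\mathbb Q}$ such that the functionals $c_{d_i}$ are linearly independent.

Each map $(c_{d_1},\dots,c_{d_n}):C_b(\mathbb R)\to\mathbb C^n$ is surjective and open. So every nonzero polynomial with rational coefficients in finitely many $c_{d_i}$ has a closed, nowhere dense zero set. By Baire's theorem there is an $F$ for which the numbers $c_{d_i}(F)$ are algebraically independent over $\mathbb Q$.

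**This $\xi_F$ is not holonomic.** Suppose that it is, and let $\mathfrak a\subset D(G)$ be its annihilator. This left ideal is finitely generated, so it is defined over a finitely generated field $k\subset\mathbb C$.

Let $\mathfrak m\subset\mathbb C[G]$ be the ideal of $e$. By holonomicity, the fibre $D(G)/(\mathfrak mD(G)+\mathfrak a)$ is finite-dimensional. Therefore $D_k/(\mathfrak m_kD_k+\mathfrak a_k)$ is finite-dimensional over $k$. The $k$-linear map $d\mapsto c_d(F)$ factors through this quotient.

All the numbers $c_{d_i}(F)$ thus lie in a finite-dimensional $k$-subspace of $\mathbb C$, and hence in a field of finite transcendence degree over $\mathbb Q$. This contradicts their algebraic independence and completes the proof of Theorem A. ∎
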